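\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\bK}{\mathbf K}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\df}{\operatorname{def}}
\renewcommand{\Re}{\operatorname{Re}}

\title[The Cauchy problem for the HCMA in $C^{1,1}$]
{The Cauchy problem for the homogeneous complex Monge--Amp\`ere equation in $C^{1,1}$: uniqueness and lifespan}
\author{Claude}
\date{Autonomous unpublished manuscript}

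\begin{document}

\begin{abstract}
We prove that on any compact K\"ahler manifold a $C^{1,1}$ geodesic issuing from a smooth K\"ahler metric is determined by its initial velocity. Rubinstein and Zelditch proved this for nondegenerate $C^3$ solutions, and it is false for bounded solutions. Our theorem allows degenerate solutions and applies to the weak geodesic between any two K\"ahler potentials. We show that almost every Hamiltonian orbit of the Cauchy data continues analytically for as long as a $C^{1,1}$ solution exists, and that the resulting Moser maps determine the solution. As a consequence, a generic smooth initial velocity admits no $C^{1,1}$ solution for any positive time. The complex characteristics are constructed as limits of random holomorphic curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and write $dd^c=i\partial\bar\partial$. This article concerns the initial value problem for geodesics in
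$$
\mathcal H_\omega=\{\vp\in C^\infty(M):\ \omega_\vp:=\omega+dd^c\vp>0\},
$$
with the metric $\int_M\zeta\eta\,\omega_\vp^n$ of Mabuchi, Semmes and Donaldson \cite{M,S,Do}. We take the initial metric as the reference metric, so that the initial potential is $0$. Write $\tau=s+it\in S_T=[0,T]\times\RR$. A geodesic with initial velocity $v:M\to\RR$ solves the following Cauchy problem for the homogeneous complex Monge--Amp\`ere equation (HCMA):
\begin{equation}\label{CP}
\begin{aligned}
\Omega:=\omega+dd^c\vp\ge0,\qquad \Omega^{n+1}&=0&&\text{on } S_T\times M,\\
\vp=0,\qquad \partial_s\vp&=v&&\text{on }\{s=0\}.
\end{aligned}
\end{equation}
By a \emph{$C^{1,1}$ solution} we mean a solution whose first derivatives are Lipschitz on compact subsets of $S_T\times M$. The forms $\omega_{\vp_\tau}$, where $\vp_\tau=\vp(\tau,\cdot)$, may degenerate.

First, we prove that such a solution is unique. We then describe it in terms of Hamiltonian mechanics in complex time, and deduce that for generic data it does not exist.

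\subsection{Uniqueness of weak solutions of the HCMA}

Rubinstein--Zelditch \cite[Theorem 1.1]{RZ} proved uniqueness for \eqref{CP} among nondegenerate $C^3$ solutions, and characterized the data for which such a solution exists. The geodesics produced by the Dirichlet problem need not lie in that class. The weak geodesic joining two points of $\mathcal H_\omega$ is $C^{1,1}$, by Chen \cite{Ch} and Chu--Tosatti--Weinkove \cite{CTW}. It need not be $C^2$, by Darvas--Lempert \cite{DL}, and it can degenerate on an open set, by Xiao--Yao \cite{XY}.

Darvas \cite[Question 5.1]{Da} asked whether bounded weak geodesics from $0$ are determined by their initial velocity. Xiao \cite[Theorem B]{X} recently gave a counterexample on $\mathbb P^1$. Our main result is that uniqueness does hold in the optimal regularity class of the Dirichlet problem.

\begin{thm}\label{Main} {\rm ($C^{1,1}$ uniqueness)}
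For any $v$ and any $T>0$, the Cauchy problem \eqref{CP} has at most one $C^{1,1}$ solution, and this solution is independent of $t$.
\end{thm}

In particular, the Dirichlet-to-Neumann map, which sends $\vp_T\in\mathcal H_\omega$ to the initial velocity of the weak geodesic from $0$ to $\vp_T$, is injective on all of $\mathcal H_\omega$.

\subsection{Moser maps, lifespan, and ill-posedness}

Define the Hamiltonian vector field $Y_v$ by $\iota_{Y_v}\omega=\frac12dv$. If $v$ is semiconcave, then $Y_v$ is bounded and of bounded variation. By Ambrosio \cite{A} it then has a measure-preserving flow $\exp tY_v$, defined almost everywhere.

\begin{thm}\label{Moser} {\rm (Moser maps of a $C^{1,1}$ solution)}
Suppose that \eqref{CP} has a $C^{1,1}$ solution $\vp$. Then $v$ is semiconcave. For almost every $z\in M$ and every $T'<T$, there are $\eps>0$ and a Lipschitz map $\tau\mapsto f_\tau(z)$ from $[0,T']\times[-\eps,\eps]$ to $M$, holomorphic in the interior, with $f_{it}(z)=\exp(tY_v)z$. Moreover,
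\begin{equation}\label{Laws}
(f_s)_*\,\omega^n=\omega_{\vp_s}^n,\qquad \dot\vp_s\circ f_s=v\ \text{ a.e.},\qquad 0\le s<T.
\end{equation}
\end{thm}

There are two obstructions to classical solvability in \cite{RZ}: the orbits must continue analytically, and the Moser maps $f_s$ must be invertible. Theorem \ref{Moser} shows that the first persists for $C^{1,1}$ solutions, in the form stated. The second persists as well.

\begin{cor}\label{Cor} {\rm (Lifespan)}
Let $v$ be smooth. Suppose that every orbit of $Y_v$ extends holomorphically to $S_T$, with $f_s(z)$ smooth on $[0,T]\times M$. If \eqref{CP} has a $C^{1,1}$ solution, then every $f_s$ is a diffeomorphism and the solution is a smooth path in $\mathcal H_\omega$.
\end{cor}

\begin{proof}
By continuity \eqref{Laws} also holds at $s=T$. Since $\omega_{\vp_s}^n\le C\omega^n$, it gives $|\det df_s|\ge1/C$. So $f_s$ is a covering map homotopic to the identity, hence a diffeomorphism. Then $\dot\vp_s=v\circ f_s^{-1}$ is smooth and $\omega_{\vp_s}^n>0$.
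\end{proof}

By \cite[Theorem 1.5]{RZ}, the velocities with no $C^3$ solution are dense in $C^3(M)$. The next result replaces density by genericity, holds in the smooth topology, and excludes $C^{1,1}$ solutions.

\begin{thm}\label{Generic} {\rm (Generic ill-posedness)}
Let $r\in\{2,3,\dots,\infty\}$. The set of $v\in C^r(M)$ for which \eqref{CP} has a $C^{1,1}$ solution for some $T>0$ is meagre in $C^r(M)$.
\end{thm}

We do not give a criterion for the existence of a $C^{1,1}$ solution with general data, and we do not decide uniqueness in the classes between $C^{1,1}$ and $L^\infty$.

\subsection{Complex characteristics below $C^2$}

The proof in \cite{RZ} uses the Monge--Amp\`ere foliation of Bedford--Kalka \cite{BK}, which comes from the Frobenius theorem. Yang--You \cite{YY} recently constructed this foliation for $C^2$ solutions in $\CC^2$, on the set where the Levi form is nonzero. On the other hand, Dujardin \cite{Du2} found local solutions, of class $C^{1,\alpha}$ for all $\alpha<1$, whose currents are supported on sets containing no holomorphic disc. See also Ross--Witt Nystr\"om \cite{RWN} for the failure of global foliations by discs.

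We show that a $C^{1,1}$ solution of \eqref{CP} has leaves over discs of radius $\delta$, outside a set of Monge--Amp\`ere mass $O(\delta^2\log\frac1\delta)$ on average. About $1/\delta$ discs are needed to cross the strip, so almost every leaf crosses it. A second estimate attaches the leaves to the initial hypersurface.

The leaves are limits of zero sets of Gaussian holomorphic maps, as studied by Shiffman--Zelditch \cite{SZ}. We bound the total curvature of these curves in terms of their area. The principle that such a bound produces discs in the limit is due to Dujardin, de Th\'elin and Dinh \cite{Du1,dT,Di}. Our bound rests on an $O(1/k)$ estimate for Monge--Amp\`ere masses, of the kind found by Phong--Sturm \cite{PS} in the polarized case. As $M$ need not be projective, we use local Bergman kernels (compare \cite{BB}) and glue them by Demailly's method \cite{De}. To reach the initial hypersurface we divide these kernels by the Bergman kernel of the base. Lemma \ref{Pos} shows that the quotient is still a covariance.

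\subsection{Organization}

Section \ref{SecLeaves} collects properties of leaves. The Bergman kernel estimates are in Section \ref{SecBergman}, and the leaves are constructed in Section \ref{SecRandom}. Theorems \ref{Main} and \ref{Moser} are proved in Section \ref{SecMain}, and Theorem \ref{Generic} in Section \ref{SecGeneric}.

\section{Leaves of a $C^{1,1}$ solution}\label{SecLeaves}

Fix a $C^{1,1}$ solution $\vp$ and a number $a>0$. Put
$$
R=(0,T)\times(-a,a),\qquad I=\{0\}\times(-a,a),\qquad R^+=R\cup I.
$$
Let $\mu_\tau=\omega_{\vp_\tau}^n$ and $V=\int_M\omega^n$. Coordinate balls $B\subset M$ are taken relatively compact in their charts. We write $\omega=dd^c\Phi$ near $\bar B$ and put $u=\Phi+\vp$. Constants $C,c>0$ may depend on $\vp$ and on the sets involved. Unless stated otherwise, they do not depend on the parameters $k$ and $\delta$ introduced below. We use the comparison principle \cite{BT,Ch} on $R\times B$ and on $R\times M$.

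\subsection{Semiconcavity at the initial time}

Given $(it_0,z_0)\in I\times M$, centre the coordinates at $z_0$. After subtracting a pluriharmonic polynomial and shrinking $B$, we have $c|z|^2\le\Phi\le C|z|^2$. For large $A$, the function $\rho=u+As-\Re(\tau-it_0)^2$ satisfies
\begin{equation}\label{rho}
dd^c\rho=\Omega,\qquad \rho\ge c|z|^2+s+(t-t_0)^2,\qquad \rho(s+it_0,0)\le Cs.
\end{equation}

\begin{lem}\label{Semi}
The functions $\vp_\tau/s$ are uniformly semiconcave for $t$ in a compact subset of $(-a,a)$. In particular $v$ is semiconcave.
\end{lem}

\begin{proof}
We use second differences, as in \cite{BT}. For small $y\in\CC^n$ let $D_yu=u(\tau,z+y)+u(\tau,z-y)-2u(\tau,z)$. Let $P_y(z)$ be the first-order Taylor polynomial of $D_y\Phi$ at $0$. Then $D_yu-P_y$ is at most $C|y|^2$ everywhere, and at most $C|y|^2|z|^2$ when $s=0$. By \eqref{rho},
$$
D_yu-P_y\le C|y|^2\rho\qquad\text{on }\partial(R\times B).
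$$
This inequality says that a certain plurisubharmonic (psh) function is at most $(2+C|y|^2)u$. Hence it holds on $R\times B$. At $(s+it_0,0)$ it reads $D_y\vp\le Cs|y|^2$.
\end{proof}

\subsection{Uniqueness and gluing of leaves}

\begin{definition}
A \emph{leaf} over a connected open set $U\subset R$ is a holomorphic map $h:U\to M$ such that $u(\tau,h(\tau))$ is harmonic in every chart. A point $(\tau,z)$ is \emph{regular} if $u(\tau,\cdot)$ has a second-order Taylor expansion at $z$ with positive definite Levi form.
\end{definition}

For each $\tau$, the point $(\tau,z)$ is regular for $\mu_\tau$-almost every $z$.

\begin{lem}\label{Lift}
The functions $\partial_\tau u$ and $\partial_{z_j}u$ are holomorphic along every leaf.
\end{lem}

\begin{proof}
Let $w(\tau)\in\CC^{n+1}$ be holomorphic. The functions $\eps^{-1}[u((\tau,h)+\eps w)-u(\tau,h)]$, $\eps>0$, are subharmonic, and so is their limit $2\Re(\partial u\cdot w)$. Replacing $w$ by $-w$ and $\pm iw$ shows that $\partial u\cdot w$ is harmonic. Apply this to $w=w_0$ and $w=\tau w_0$ with $w_0$ constant.
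\end{proof}

\begin{lem}\label{Germ}
At most one germ of a leaf passes through a regular point.
\end{lem}

\begin{proof}
Suppose $h$ and $\tilde h$ are distinct germs through the point. Translate it to $\tau=0$ and write $\tilde h-h=\tau^lw(\tau)$, with $l\ge1$ and $w_0=w(0)\ne0$. Put
$$
\Psi(\tau,y)=u(\tau,h+y)-u(\tau,h)-2\Re\big(\partial_zu(\tau,h)\cdot y\big),\qquad
\Psi_r(\tau,y)=r^{-2l}\Psi(r\tau,r^ly).
$$
By Lemma \ref{Lift}, $\Psi_r(\cdot,y)$ is subharmonic, and $\Psi_r(\tau,\tau^lw(r\tau))$ is harmonic and vanishes at $0$. Also $|\Psi_r|\le C|y|^2$ and $|\nabla_y\Psi_r|\le C|y|$.

Along a sequence $r\to0$, each $\Psi_r(\cdot,y)$ therefore converges in $L^1_{\rm loc}(\CC)$ to a bounded subharmonic function, that is, to a constant $c(y)$. The submean inequality gives $c(y)\ge q(y)$, where $q=\lim\Psi_r(0,\cdot)$ is the quadratic Taylor term of $u(0,\cdot)$. By the Lipschitz bound in $y$, the function $\sup_{|y|\le N}|\Psi_r(\cdot,y)-c(y)|$ tends to $0$ in $L^1_{\rm loc}$ for every $N$. Hence
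$$
0=\lim\int_{|\tau|<1}\Psi_r(\tau,\tau^lw(r\tau))=\int_{|\tau|<1}c(\tau^lw_0)\ge\int_{|\tau|<1}q(\tau^lw_0).
$$
The pluriharmonic part of $q$ integrates to zero and its Hermitian part is positive. This is a contradiction.
\end{proof}

Give the set of leaves over $U$ the topology of locally uniform convergence, and let $\ev_\tau(h)=h(\tau)$. Call a Borel measure $\nu$ on this set \emph{dominated} if $(\ev_\tau)_*\nu\le\mu_\tau$ for all $\tau\in U$.

\begin{lem}\label{Glue}
There is a largest dominated measure $\nu_U$. Its \emph{defect} $\df U:=V-\|\nu_U\|$ is increasing in $U$ and continuous under increasing unions. If $U\cap U'$ is nonempty and connected, then
$$
\df(U\cup U')\le\df U+\df U'.
$$
\end{lem}

\begin{proof}
Fix $\tau\in U$. By Lemma \ref{Germ}, all dominated measures are carried by one Borel set on which $\ev_\tau$ is injective, and hence has a Borel inverse. It follows that the maximum of two dominated measures is dominated. Increasing limits are also dominated, so $\nu_U$ exists. Restriction of leaves gives monotonicity.

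Now take $\tau\in U\cap U'$ and let $\lambda$ be the minimum of $(\ev_\tau)_*\nu_U$ and $(\ev_\tau)_*\nu_{U'}$. Its mass is at least $V-\df U-\df U'$. For $\lambda$-almost every point, the leaves through it over $U$ and over $U'$ agree on $U\cap U'$. So $\lambda$ lifts to a dominated measure over $U\cup U'$. For an increasing union, lift the decreasing limit of the measures $(\ev_\tau)_*\nu_{U_j}$ in the same way.
\end{proof}

\subsection{Boundary values of leaves}

\begin{lem}\label{Bdry}
A leaf $h$ over a rectangle $(0,\eta)\times J\subset R$ is locally Lipschitz up to $\{0\}\times J$. Put $x(t)=h(it)$. If $v$ is differentiable at $x(t)$ for almost every $t$, then $\dot x=Y_v(x)$ almost everywhere.
\end{lem}

\begin{proof}
The covector $p(\tau)=\partial_z\vp(\tau,h(\tau))$ has norm at most $Cs$. In a chart where $\omega=i\sum g_{j\bar l}\,dz_j\wedge d\bar z_l$, Lemma \ref{Lift} gives
\begin{equation}\label{dbarp}
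\partial_{\bar\tau}p_j=-\sum_l g_{j\bar l}(h)\,\overline{h_l'}.
\end{equation}
Let $\tau_0$ be close to a compact part of $\{0\}\times J$, and put $s_0=\Re\tau_0$. Let $\Lambda$ be the maximum of $(s_0/2-|\tau-\tau_0|)|h'(\tau)|$ on the disc $D(\tau_0,s_0/2)$. Suppose $\Lambda>0$, and let it be attained at $\tau_1$. For a small fixed $\eps$ put
$$
A=|h'(\tau_1)|,\qquad r=\min(\Lambda/2,\eps)/A.
$$
On $D(\tau_1,r)$ we have $|h'|\le2A$, so the image of this disc has diameter at most $4\eps$.

Integrate \eqref{dbarp} over this disc. The left side is $O(rs_0)$ by Stokes' theorem. The right side has norm at least $cr^2A$, by the mean value property of $h'$ and the smallness of $\eps$. Thus $\min(\Lambda/2,\eps)\le Cs_0$. For small $s_0$ this gives $|h'(\tau_0)|\le2\Lambda/s_0\le C$.

Next, average \eqref{dbarp} over $0<s<s_0$ and let $s_0\to0$, in the sense of distributions in $t$. The left side is $p_j(s_0+it)/2s_0+o(1)$. Gradients of uniformly convergent, uniformly semiconcave functions converge along points tending to a point of differentiability of the limit. So by Lemma \ref{Semi} the left side tends to $\frac12\partial_jv(x)$. Since $h'=-i\partial_th$, the right side tends to $-i\sum_l g_{j\bar l}(x)\overline{\dot x_l}$. Hence $\iota_{\dot x}\omega=\frac12dv$.
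\end{proof}

\section{Bergman kernels on the total space}\label{SecBergman}

We use H\"ormander's estimate in the following form. Let $W$ be psh on a pseudoconvex domain, and let $\xi$ be a $\bar\partial$-closed $(0,1)$-form with $i\bar\xi\wedge\xi\le H\,dd^cW$ for a locally bounded function $H\ge0$. Then $\bar\partial g=\xi$ has a solution with $\int|g|^2e^{-W}\le\int He^{-W}$.

\subsection{A positivity lemma}

The next lemma is an operator version of the classical inequality $\EE X^2\le2(\EE X)^2$ for log-concave distributions on a half-line. The step \eqref{curv} in its proof is Berndtsson's curvature computation \cite{Be}.

\begin{lem}\label{Pos}
Let $\cK$ be the Bergman kernel of a bounded pseudoconvex domain for a weight $e^{-W}$, with $W$ bounded and psh. If $\zeta$ is holomorphic and $\Re\zeta>0$, then the kernel $(\zeta(x)+\overline{\zeta(y)})^2\,\cK(x,y)$ is positive semidefinite.
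\end{lem}

\begin{proof}
Approximating $\zeta$ by $\eps+\zeta/(1+\eps\zeta)$, we may assume that $\zeta$ is bounded and $r:=\Re\zeta\ge c$. Let $T_F$ denote the Toeplitz operator with symbol $F$ on the weighted Bergman space, and put $A=T_\zeta$. The kernel in question is that of the operator
$$
A^2+2AA^*+A^{*2}=8T_r^2-4T_{r^2}.
$$
So we must show that $T_{r^2}\le2T_r^2$.

Let $\theta(y)=\eps\log(1+e^{y/\eps})$. Then $\theta'>0$, and $q=-\log\theta$ is convex. For $\lambda\ge0$ let $M_j(\lambda)$ be the Toeplitz operator with symbol $\theta^{(j)}(r-\lambda)$, so that $M_j'=-M_{j+1}$. Below, $\theta$ and $q$ are evaluated at $r-\lambda$.

For $g$ in the Bergman space we have $\bar\partial(q'g)=q''g\,\bar\partial r$, and $dd^c(W+q)\ge q''\,i\partial r\wedge\bar\partial r$. By H\"ormander's estimate, the squared distance in $L^2(\theta e^{-W})$ from $q'g$ to the holomorphic functions is at most $\int q''|g|^2\theta e^{-W}$. Since $q'\theta=-\theta'$, the projection of $q'g$ to the holomorphic functions has squared norm $\langle M_1M_0^{-1}M_1g,g\rangle$. As $(q'^2-q'')\theta=\theta''$, we obtain
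\begin{equation}\label{curv}
M_2\le M_1M_0^{-1}M_1.
\end{equation}
Consequently
$$
(M_0M_1^{-1}M_0)'=-2M_0+M_0M_1^{-1}M_2M_1^{-1}M_0\le-M_0.
$$
Since $M_0M_1^{-1}M_0\ge0$, integration gives $\int_0^\infty M_0\,d\lambda\le (M_0M_1^{-1}M_0)(0)$. As $\eps\to0$, the two sides tend in norm to $\frac12T_{r^2}$ and $T_r^2$.
\end{proof}

\subsection{Local estimates}

Let $k$ be a large integer. Let $\cK$ be the Bergman kernel of $R\times B$ for the weight $e^{-ku}$, let $K_R$ be the unweighted Bergman kernel of $R$, and put $K=\cK/K_R$. If $\zeta$ maps $R$ conformally onto the right half-plane, then
$$
K_R(\tau,\tau')=\frac{\zeta'(\tau)\overline{\zeta'(\tau')}}{\pi\big(\zeta(\tau)+\overline{\zeta(\tau')}\big)^2}.
$$
By Lemma \ref{Pos} there are therefore holomorphic functions $F_l$ on $R\times B$ with
\begin{equation}\label{frame}
K(x,y)=\sum_lF_l(x)\overline{F_l(y)}.
\end{equation}
We also write $K$ for the restriction to the diagonal, and set
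$$
\alpha=dd^c\log K\ge0,\qquad \beta=\log K-ku-n\log k.
$$
Let $\alpha_z$ denote the restriction of $\alpha$ to the fibres $\{\tau\}\times B$. From now on $B'\Subset B$ is any smaller ball.

\begin{lem}\label{Local}
{\rm(a)} On $R\times B'$ we have $|\beta|\le Ck$ and $\alpha_z\ge e^{-Ck}\omega$. Moreover, $\beta\ge-C\log k$ over compact subsets of $R$, and $\beta\le C$ where $\operatorname{dist}(\tau,\partial R)\le k^{-1/2}$.

{\rm(b)} If $\tilde\beta$ is defined by another pair $\tilde B'\Subset\tilde B$, then $|\beta-\tilde\beta|\le C$ on $R\times(B'\cap\tilde B')$.

{\rm(c)} For each $k$, the function $K$ and all its $z$-derivatives are $C^1$ on $R^+\times B$. On $I\times B'$ the function $\beta$ is independent of $t$, and is bounded in every $C^j(B')$ uniformly in $k$. There $\partial_s\log K=kv_k(z)$, where $v_k$ is smooth and
$$
|v_k|\le C,\qquad\|v_k-v\|_{L^1(B')}\le C/k.
$$
\end{lem}

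\begin{proof}
Let $\mathcal A$ be the unweighted Bergman space of $B$, with reproducing vectors $e_z$. Let $H(\tau)$ be the Toeplitz operator on $\mathcal A$ with symbol $e^{-ku(\tau,\cdot)}$. Our Hilbert space consists of the holomorphic maps $g:R\to\mathcal A$ with $\int_R\langle Hg,g\rangle<\infty$. Thus $K(\tau,\cdot\,;\tau',\cdot)$ is the kernel of an operator $\bK(\tau,\tau')$ on $\mathcal A$. The operator $\bK(\tau):=\bK(\tau,\tau)$ decreases when $H$ increases, and it is the identity when $H\equiv1$. Hence $e^{-Ck}\le\bK(\tau)\le e^{Ck}$.

(a) The first two bounds follow, because $K=\|\bK^{1/2}e_z\|^2$ and
$$
K\,\partial_\xi\bar\partial_\xi\log K=\min_{\lambda\in\CC}\|\bK^{1/2}(\bar\partial_\xi e_z-\lambda e_z)\|^2,\qquad\xi\in\CC^n.
$$
The Ohsawa--Takegoshi theorem \cite{OT} for extension from a point gives $\cK\ge ce^{ku}$, and so the third bound. Now let $d=\operatorname{dist}(\tau,\partial R)\le k^{-1/2}$. On the polydisc with radius $d$ in $\tau$ and $k^{-1/2}$ in $z$, the function $ku$ is affine up to $O(1)$. The submean inequality gives $\cK\le Cd^{-2}k^ne^{ku}$, while $K_R\ge cd^{-2}$ by Koebe's theorem.

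(b) Given $z_0\in B'\cap\tilde B'$, let $U\subset B\cap\tilde B$ be a ball about $z_0$ of fixed small radius. The function $\beta$ defined with $U$ in place of $B$ changes by $O(1)$ under a change of chart or potential. So it suffices to compare the kernels of $R\times U$ and $R\times B$ on $R\times\{z_0\}$. One inequality follows by restriction. For the other, multiply a holomorphic function on $R\times U$ by a cutoff in $z$. Then correct it by H\"ormander's estimate with the weight $ku+n\log|z-z_0|^2+|\tau|^2+|z|^2$. The result is holomorphic on $R\times B$, has the same values on $R\times\{z_0\}$, and has at most $C$ times the original norm.

(c) We first prove regularity up to $I$; in this step constants may depend on $k$. We have $H=H_0+sH_1+O(s^2)$, with $H_0,H_1$ independent of $t$. Put
$$
E(\tau)=\exp\big(\tfrac\tau2H_0^{-1/2}H_1H_0^{-1/2}\big)H_0^{1/2}.
$$
Then $e^{-Cs^2}E^*E\le H\le e^{Cs^2}E^*E$ on $R$. Since $E$ is holomorphic and invertible, $\bK$ lies between the two operators $(K_\pm/K_R)(E^*E)^{-1}$, where $K_\pm$ is the scalar Bergman kernel of $R$ for the weight $e^{\pm Cs^2}$.

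By the extremal property and the Cauchy--Schwarz inequality,
$$
\langle e^{\pm Cs'^2}\rangle^{-1}\le K_\pm(\tau)/K_R(\tau)\le\langle e^{\mp Cs'^2}\rangle.
$$
Here the brackets denote the average in $\tau'=s'+it'$ for the probability density $|K_R(\tau',\tau)|^2/K_R(\tau)$. The Riemann map from $R$ to the disc extends holomorphically past $\bar R$ by reflection. So for $\tau$ near a compact part of $I$ this density is at most $Cs^2|\tau'+\bar\tau|^{-4}$. Therefore
$$
G:=\bK-(E^*E)^{-1}=O(s^2|\log s|).
$$
By positivity, $\|\bK(\tau,\tau')\|^2\le\|\bK(\tau)\|\,\|\bK(\tau')\|\le C$. Cauchy's estimates then give $\nabla^3G=O(s^{-3})$. Taylor's formula on discs of radius $s^{5/3}$ now yields $\nabla G=O(s^{1/3}|\log s|)$. Hence $\bK$ is $C^1$ up to $I$ in operator norm, with $\bK=H_0^{-1}$ and $\partial_s\bK=-H_0^{-1}H_1H_0^{-1}$ on $I$.

So on $I$ the kernel $K$ is the Bergman kernel $K^0$ of $(B,e^{-k\Phi})$. The weight $\Phi$ is smooth and strictly psh. Thus $k^{-n}K^0e^{-k\Phi}$ converges in $C^\infty_{\rm loc}(B)$ to a positive function (see \cite{HM}), which gives the bounds on $\beta$. The formula for $\partial_s\bK$ gives
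$$
v_k(z)=\int_Bv\,dm_z,\qquad dm_z(y)=\frac{|K^0(y,z)|^2}{K^0(z)}\,e^{-k\Phi(y)}dy.
$$
Here $m_z$ is a probability measure with mean $z$. The function $(\bar y_j-\bar z_j)K^0(y,z)$ is orthogonal to the holomorphic functions of $y$, so H\"ormander's estimate gives $\int|y-z|^2dm_z\le C/k$. Semiconcavity of $v$ then implies $v_k\le v+C/k$.

Let $dm=K^0e^{-k\Phi}dz$, and let $\chi\ge0$ be a cutoff in $B$ equal to $1$ on $B'$. The measure $dm_z(y)\,dm(z)$ is symmetric, so
$$
\int\chi(v-v_k)\,dm=\frac12\iint(\chi(z)-\chi(y))(v(z)-v(y))\,dm_z(y)\,dm(z)=O(k^{n-1}).
$$
Together with the one-sided bound, this proves the $L^1$ estimate.
\end{proof}

\subsection{Global estimates}

We now use the compactness of $M$ and the equation $\Omega^{n+1}=0$. For $\sigma\ge0$ put
$$
\gamma_\sigma=i\,d\tau\wedge d\bar\tau+\sigma^2dd^c|z|^2.
$$

\begin{prop}\label{Global}
We have $\beta\le C$ on $R\times B'$. For compact sets $Q\subset R^+$ and $Q'\subset R$,
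\begin{align}
\int_{Q\times B'}\alpha^n\wedge(k\Omega+\gamma_1)&\le Ck^n,\label{mass}\\
\int_{Q'\times B'}|\beta|\,\alpha^n\wedge\gamma_1&\le Ck^n.\label{betamass}
\end{align}
\end{prop}

\begin{proof}
\emph{Gluing.} Choose finitely many balls $B_j'\Subset B_j''\Subset B_j$, $j\ge0$, such that the $B_j'$ cover $M$, with $B_0'=B'$ and $B_0=B$. The functions $w_j=\beta_j+k\vp$ are smooth and $k\omega$-psh on $R\times B_j$. By Lemma \ref{Local}(b), $|w_j-w_l|\le C_0$ over $B_j''\cap B_l''$.

Choose smooth functions $\eta_j(z)$ equal to $-C_0-2$ near $\partial B_j''$. Require $\eta_0=C_0+2$ on $B'_0$. For $j\ge1$ require $\eta_j\le0$, with equality on $B_j'$. Let $w$ be the regularized maximum, with parameter $1$, of the functions $w_j+\eta_j$ with $z\in B_j''$. It is smooth on $R\times M$ and equals $w_0+C_0+2$ over $B'$. For $m=k+C$ with $C$ large, put
$$
\psi=w/m,\qquad\Theta=\omega+dd^c\psi\ge0.
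$$

By Lemma \ref{Local}(a), $m(\psi-\vp)\le C_1$ near $\partial R\times M$. The comparison principle gives
$$
b:=m(\psi-\vp)-C_1\le0\qquad\text{on }R\times M.
$$
Also $b\ge-Ck$ and $dd^cb=m(\Theta-\Omega)$. Over $B'$ we have $b=\beta+O(1)$ and $\alpha\le m\Theta$. In particular $\beta\le C$ there. By Lemma \ref{Local}(c), on $I\times M$ the function $b$ is independent of $t$, and
\begin{equation}\label{init}
\|b\|_{C^2(M)}+\|\partial_s\psi\|_{L^\infty(M)}+\|\partial_sb\|_{L^1(M)}\le C.
\end{equation}

\emph{Energies.} For $p=n,n+1$ let $S_p=\sum_{j=0}^{p-1}\Theta^j\wedge\Omega^{n-j}$. Consider the fibre integrals
$$
e_p(\tau)=\int_Mb\,S_p,\qquad e_0(\tau)=\int_M(\psi-C)\sum_{j=0}^{n-1}\Theta^j\wedge\omega^{n-j},
$$
where $C\ge\sup\psi$. All three are nonpositive. They are subharmonic, since $\Omega^{n+1}=0$ gives
$$
dd^ce_p=m\int_M\Theta^p\wedge\Omega^{n+1-p},\qquad dd^ce_0=\int_M\Theta^n\wedge\omega.
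$$
Each of these functions $e$ has a constant value $e(0)=O(1)$ on $I$. We claim that $|e-e(0)|\le Cs$ in a neighbourhood, depending on $k$, of any compact part of $I$. Indeed,
$$
e_p(\tau)-e_p(0)=\int_M(b_\tau-b_0)S_{p,\tau}+\int_Mb_0\,(S_{p,\tau}-S_{p,0}).
$$
For small $s$ we have $S_{p,\tau}\le C\omega^n$, so the first term is $O(s)$ by \eqref{init}. In the second, integrate by parts to move $dd^c$ from $\psi_\tau-\psi_0$ and $\vp_\tau$, which are $O(s)$, onto $b_0$. The same argument applies to $e_0$.

The function $\varpi=\sinh(\pi(T-s)/2a)\cos(\pi t/2a)$ is harmonic, positive and without critical points on $R^+$. It vanishes on the other three sides of $R$. Choose a smooth convex $g\ge0$, vanishing near $0$, such that $\chi=g(\varpi)$ and $dd^c\chi$ are positive on $Q$.

Let $\kappa=\kappa_0(s/\eta)$, where $\kappa_0$ is smooth and nondecreasing, vanishes near $0$, and equals $1$ on $[1,\infty)$. By the claim, for small $\eta$,
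$$
\int\kappa\chi\,dd^ce=\int(e-e(0))\,dd^c(\kappa\chi)=\int\kappa\,e\,dd^c\chi+O(1).
$$
Letting $\eta\to0$ gives $\int\chi\,dd^ce+\int|e|\,dd^c\chi\le C$. Therefore
\begin{equation}\label{energy}
\int_{Q\times M}\Theta^n\wedge\big(m\Theta+m\Omega+\omega+|b|\gamma_0\big)\le C.
\end{equation}
Since $\int_M\Theta^n=V$ on each fibre, \eqref{mass} follows.

\emph{The weighted mass.} Let $\chi(\tau)$ now be a cutoff in $R$ equal to $1$ on $Q'$. As $\vp$ is Lipschitz, $dd^c(\chi^2\vp)\le\chi^2dd^c\vp+\frac12\chi^2\omega+C\gamma_0$. Equivalently,
$$
\tfrac12\chi^2\omega\le\chi^2\Omega-dd^c(\chi^2\vp)+C\gamma_0.
$$
Multiply by $|b|\Theta^n$ and integrate. The first and third terms on the right are bounded, by \eqref{energy} and $|b|\le Ck$. The second equals $m\int\chi^2\vp\,(\Theta-\Omega)\wedge\Theta^n$, which is also bounded by \eqref{energy}. This proves \eqref{betamass}.
\end{proof}

\section{Random curves and the existence of leaves}\label{SecRandom}

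Let $G_j=\sum_l\xi_{jl}F_l$ for $1\le j\le n$, where the $F_l$ are as in \eqref{frame} and the $\xi_{jl}$ are independent standard complex Gaussians. Since $K>0$, almost surely $0$ is a regular value of $G=(G_1,\dots,G_n)$. Then $Z=\{G=0\}$ is a smooth complex curve, closed in $R\times B$.

Let $\EE_x$ denote expectation conditioned on $G(x)=0$. Under this conditioning the $dG_j(x)$ are independent Gaussian covectors, with $\EE_x(i\,dG_j\wedge d\bar G_j)=K\alpha$. For a weight $g=g(x,dG(x))$, the Kac--Rice formula \cite[Chapter 6]{AW} reads
\begin{equation}\label{KR}
(2\pi)^n\,\EE\big(g\,[Z]\big)=K^{-n}\,\EE_x\Big(g\bigwedge_{j=1}^n i\,dG_j\wedge d\bar G_j\Big).
\end{equation}
In particular $(2\pi)^n\EE[Z]=\alpha^n$. Likewise, the zeros in any fixed fibre have intensity $(\alpha_z/2\pi)^n$.

\subsection{The Jacobian}

Let $\sigma\ge0$ be a constant or the function $s$. Let $dV=\gamma_1^{n+1}/(n+1)!$, and define $N_\sigma$ and $a_\sigma$ by
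$$
\gamma_\sigma\wedge\bigwedge_j i\,dG_j\wedge d\bar G_j=N_\sigma\,dV,\qquad
\gamma_\sigma\wedge\alpha^n=k^na_\sigma\,dV.
$$
The signed maximal minors $(J_0,\dots,J_n)$ of $dG$ form a nonvanishing holomorphic tangent field on $Z$, and $N_\sigma=|J_0|^2+\sigma^2\sum_{j\ge1}|J_j|^2$. Set
$$
\ell_\sigma=\log N_\sigma-nku-n(n+1)\log k,\qquad L_\sigma=n\beta+\log a_\sigma,
$$
and let $\cR_\sigma=(2\pi)^n\EE(\ell_\sigma[Z])$.

\begin{lem}\label{Jac}
{\rm(a)} The coefficients of the form $\cR_\sigma-L_\sigma\alpha^n$ are $O(k^na_1)$.

{\rm(b)} There is a constant $c_n$ such that $\cR_0-(L_0+c_n)\alpha^n$ has zero wedge product with $d\tau$ and with $d\bar\tau$.

{\rm(c)} For compact $Q\subset R^+$, we have $-Ck\le L_s\le C$ on $(Q\cap R)\times B'$.
\end{lem}

\begin{proof}
(a) We have $\ell_\sigma-L_\sigma=\log(N_\sigma/\EE_xN_\sigma)$. Let $\Xi$ be a standard complex Gaussian $n\times n$ matrix. For $\sigma=0$, the quotient $N_\sigma/\EE_xN_\sigma$ is distributed as $|\det\Xi|^2/n!$. For $\sigma>0$, diagonalizing $\alpha$ with respect to $\gamma_\sigma$ shows that it is a convex combination of $n+1$ variables with this distribution. So the quotient and its logarithm have second moments bounded in terms of $n$. The coefficients of $\bigwedge i\,dG_j\wedge d\bar G_j$ are $O(N_1)$. Now apply \eqref{KR} and the Cauchy--Schwarz inequality.

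(b) Write $\alpha=\sum_{l=1}^ni\theta_l\wedge\bar\theta_l+\lambda^2\gamma_0$ at $x$, with $\theta_1,\dots,\theta_n,d\tau$ a coframe. Under the conditioning,
$$
K^{-1/2}dG_j=\sum_l\Xi_{jl}\theta_l+\lambda\xi_j\,d\tau,
$$
where the $\xi_j$ are standard Gaussians independent of $\Xi$. Also $\ell_0-L_0=\log(|\det\Xi|^2/n!)$. After wedging \eqref{KR} with $d\tau$, every term involving $\lambda$ is linear in the $\bar\xi_j$, and so has mean zero. The remaining term is $(L_0+c_n)\,d\tau\wedge\alpha^n$.

(c) The lower bound follows from $L_s\ge L_0$ and Lemma \ref{Local}(a). For the upper bound at $x$, multiply $(F_l)$ by $e^{-kP}$, where $P$ is complex affine and $2\Re P$ is tangent to $u$ at $x$. The resulting vector has squared norm $k^ne^\beta$ at $x$. By Proposition \ref{Global}, its squared norm is at most $Ck^n$ on the polydisc about $x$ with radius $csk^{-1/2}$ in $\tau$ and $k^{-1/2}$ in $z$. Cauchy's estimates give $\alpha\le Cke^{-\beta}s^{-2}\gamma_s$. Hence $a_s\le Ce^{-n\beta}$.
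\end{proof}

\subsection{The curvature estimate}

Give the ambient space the metric $\sigma^{-2}|d\tau|^2+|dz|^2$, where either $\sigma=\delta\in(0,\frac12]$ or $\sigma=s$. In the first case it is flat. In the second it is the product of the hyperbolic plane and $\CC^n$. Let $dA$ and $\II$ be the area element and second fundamental form of $Z$, and let $\vartheta$ be the angle between $Z$ and the $\tau$-direction. Define a positive measure on $Z$ by
$$
\fm=(|\II|^2+\sin^2\vartheta)\,dA+k\,dd^c(u|_Z).
$$

\begin{prop}\label{Curv}
{\rm(a)} If $\sigma=\delta$ and $Q'\subset R$ is compact, then $\EE\,\fm(Q'\times B')\le Ck^n\log\frac1\delta$.

{\rm(b)} If $\sigma=s$, every point of $I$ has a neighbourhood $Q$ in $R^+$, independent of $k$, with $\EE\,\fm(Q\times B')\le Ck^n$.
\end{prop}

\begin{proof}
The Gauss curvature $\mathsf K$ of $Z$ satisfies $-\mathsf K\,dA=dd^c\log(N_\sigma/\sigma^2)$. By the Gauss equation, $-\mathsf K=\frac12|\II|^2$ if $\sigma=\delta$, and $-\mathsf K=\frac12|\II|^2+\cos^4\vartheta$ if $\sigma=s$. In the second case $dd^c\log s^{-2}=\cos^2\vartheta\,dA$. So in both cases
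$$
\tfrac12|\II|^2dA\le dd^c\log N_\sigma+\sin^2\vartheta\,dA.
$$
Since $\sin^2\vartheta\,dA=\frac12dd^c|z|^2$ on $Z$, taking expectations gives
$$
(2\pi)^n\EE\,\fm\le2\,dd^c\cR_\sigma+C\alpha^n\wedge(k\Omega+\gamma_1).
$$
The last term is controlled by \eqref{mass}. It remains to bound $dd^c\cR_\sigma$ from above against suitable nonnegative test functions. These may be $C^{1,1}$, because $\cR_\sigma$ has locally bounded coefficients.

(a) We have $\delta^2a_1\le a_\delta\le a_1$. On compact subsets of $R\times B$, Lemma \ref{Jac}(c) gives $a_1\le Ce^{-n\beta}$, and hence $a_1|\log a_1|\le1+Ca_1(1+|\beta|)$. By Lemma \ref{Jac}(a), the coefficients of $\cR_\delta$ are bounded by
$$
Ck^n\big(1+a_1|\beta|+a_1\log\tfrac1\delta\big).
$$
Use any fixed cutoff as test function, and apply \eqref{mass} and \eqref{betamass}.

(b) By compactness it suffices to work near one point of $I\times\bar B'$. Let $\rho$ be the function \eqref{rho} at that point. Put $\chi=g(\rho)$, where $g\ge0$ is smooth, convex, and positive exactly on $(-\infty,\eps)$. For small $\eps$ the function $\chi$ has compact support in $R^+\times B$. The form $dd^c\chi$ is bounded, and
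$$
dd^c\chi\ge-C\Omega.
$$
We test against $\kappa\chi$, with $\kappa=\kappa_0(s/\eta)$ as before, and let $\eta\to0$ with $k$ fixed. Write $dd^c(\kappa\chi)=\kappa\,dd^c\chi+\Gamma$, where
$$
\Gamma=\chi\,dd^c\kappa+d\kappa\wedge d^c\chi+d\chi\wedge d^c\kappa.
$$

Lemma \ref{Jac}(c) gives $L_s\,dd^c\chi\le C(k\Omega+\gamma_1)$. By Lemma \ref{Jac}(a) and \eqref{mass},
$$
\int\kappa\,\cR_s\wedge dd^c\chi\le Ck^n.
$$

Next we replace $\cR_s$ by $\cR_0$ in the term containing $\Gamma$. Write $z'=dz/d\tau$ on $Z$. The form $\Gamma|_Z$ is supported in $\{s\le\eta\}$ and is bounded by $C(\eta^{-2}+\eta^{-1}|z'|)\gamma_0$. On that set
$$
0\le\ell_s-\ell_0=\log(1+s^2|z'|^2)\le\min(\eta^2|z'|^2,\eta|z'|).
$$
So $|\int(\cR_s-\cR_0)\wedge\Gamma|$ is at most $C$ times the mass of $\alpha^n\wedge\gamma_1$ on $\operatorname{supp}\chi\cap\{s\le\eta\}$. This tends to $0$ by \eqref{mass}.

Put $L=L_0+c_n$. Lemma \ref{Jac}(b) and an integration by parts give
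$$
\int\cR_0\wedge\Gamma=\int L\,\alpha^n\wedge\Gamma=\int d\kappa\wedge(L\,d^c\chi-\chi\,d^cL)\wedge\alpha^n.
$$
The last integrand contains no second $\tau$-derivatives of $K$. By Lemma \ref{Local}(c), the integral converges to the integral of $(L\,d^c\chi-\chi\,d^cL)\wedge\alpha^n$ over $I\times B$.

On this hypersurface $d^c=d^c_z+\frac12dt\,\partial_s$ on functions, and $\alpha=\alpha_z+\frac k2dv_k\wedge dt$. The integrand contains $dt$ exactly once. So it is $k^n$ times a linear expression in
$$
\partial_s\chi,\qquad dv_k,\qquad\partial_sL=nk(v_k-v)+\operatorname{tr}_{\alpha_z/k}dd^cv_k.
$$
The coefficients are formed from the restrictions of $\chi$, $L$ and $\alpha_z/k$ to $s=0$. They are compactly supported and bounded in every $C^j$, and $\alpha_z/k\to\omega$. Integrate by parts in $z$ to remove the derivatives from $v_k$. The boundary integral is then at most
$$
Ck^n\big(1+\|v_k\|_{L^\infty}+k\|v_k-v\|_{L^1}\big)\le Ck^n,
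$$
again by Lemma \ref{Local}(c).
\end{proof}

\subsection{From curvature to graphs}

Fix $0<r\le\frac12$, and let $\cB(x,r)$ denote the intrinsic ball in $Z$. Given $\eps>0$, call $x\in Z$ \emph{good} if $\fm(\cB(x,r))<\eps$, and \emph{bad} otherwise. The next lemma combines the $\eps$-regularity argument of Choi--Schoen \cite{CS} with a standard area comparison.

\begin{lem}\label{Graph}
There are $\eps,c,C>0$, depending only on $n$ and $r$, with the following property. Let $W\subset R\times B$ be open, and let $W'\subset W$ lie at distance more than $2r$ from the complement of $W$.

{\rm(a)} If $x=(\tau,z)\in Z\cap W'$ is good, then $\cB(x,r)$ contains a holomorphic graph through $x$ over $D(\tau,c\sigma(\tau))$.

{\rm(b)} The bad points of $Z\cap W'$ have area at most $C\fm(W)$.
\end{lem}

\begin{proof}
Up to isometry there are only two ambient spaces, and both are complete and homogeneous. The balls $\cB(x,2r)$ with $x\in W'$ are relatively compact in $Z\cap W$.

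(a) We use the following fact. A complex curve with bounded $\II$ on an intrinsic ball contains a graph of definite size over its tangent line at the centre, and such graphs subconverge smoothly.

If (a) fails, there are pointed curves $(Z_j,x_j)$ with $\fm(\cB(x_j,r))\to0$ for which the conclusion fails with $c=1/j$. Suppose that $|\II|$ is unbounded on the balls $\cB(x_j,r/2)$. Choose $y_j$ maximizing $(\frac34r-d(x_j,y))|\II|(y)$, and rescale so that $|\II|(y_j)=1$. Along a subsequence, $|\II|\le2$ on unit balls about $y_j$, and we obtain a limit curve with $\II\ne0$. This contradicts the scale invariance of $\int|\II|^2dA$.

So $|\II|$ is bounded, and graphs of fixed size about $x_j$ subconverge. The limit has $\vartheta=0$, so it is a horizontal disc. This contradicts the choice of $(Z_j,x_j)$.

(b) Take a maximal $2r$-separated set $\{x_j\}$ of bad points in $W'$. It has at most $\fm(W)/\eps$ elements, and the balls $\cB(x_j,2r)$ cover the bad points in $W'$. Divide their union into cells $E_j$ by assigning each point to the nearest $x_j$, breaking ties by the index. Each $E_j$ is a union of minimizing geodesics from $x_j$.

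In polar coordinates on $E_j$ we have $dA=J\,d\varrho\,d\theta$, where $J(0)=0$, $J'(0)=1$ and $J''=-\mathsf KJ\le(1+|\II|^2)J$. The geodesics have length at most $1$. Hence $J\le2+2\int|\II|^2J\,d\varrho$ along each of them, and
$$
\operatorname{Area}(E_j)\le4\pi+2\int_{E_j}|\II|^2dA.
$$
Now sum over $j$.
\end{proof}

\subsection{Passing to the limit}

By Lemma \ref{Glue}, the defect of a disc is a lower semicontinuous function of its centre and radius.

\begin{prop}\label{Defect}
{\rm(a)} For compact $Q\subset R$ and small $\delta$,
$$
\int_Q\df D(\tau,\delta)\,ds\,dt\le C\delta^2\log\tfrac1\delta.
$$
{\rm(b)} Every point of $I$ has a neighbourhood $Q$ in $R^+$ such that, for some $c>0$,
$$
\int_Q\df D(\tau,cs)\,\frac{ds\,dt}{s^2}<\infty.
$$
\end{prop}

\begin{proof}
Take $\sigma=\delta$ in case (a) and $\sigma=s$ in case (b). Apply Lemma \ref{Graph} with $W'=(Q\cap R)\times B'$, and with a slightly larger product $W$ to which Proposition \ref{Curv} applies. The radius $r$ can be chosen independently of $k$ and $\delta$.

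Let $d_k(\tau)$ be $(2\pi/k)^n$ times the expected number of bad points in $\{\tau\}\times B'$, and put $d=\liminf_kd_k$. On $Z$ we have $dA\ge\sigma^{-2}ds\,dt$. By Lemma \ref{Graph}(b), Proposition \ref{Curv} and Fatou's lemma, $\int_Qd\,\sigma^{-2}ds\,dt$ is at most $C\log\frac1\delta$ in case (a), and is finite in case (b).

Fix $\tau\in Q\cap R$ and let $D=D(\tau,c\sigma(\tau))$. Each good point $x\in\{\tau\}\times B'$ gives a graph $h_x:D\to B$, with values in a fixed compact subset of $B$. Define a measure on such maps by
$$
\nu_k=(2\pi/k)^n\,\EE\sum_{x\text{ good}}\delta_{h_x}.
$$
Distinct graphs are disjoint because $Z$ is smooth. So $(\ev_{\tau'})_*\nu_k\le(\alpha_z/k)^n$ on the fibre over each $\tau'\in D$. By Lemma \ref{Local}(a) and Proposition \ref{Global}, $\beta/k\to0$ locally uniformly. Hence $(\alpha_z/k)^n\to\mu_{\tau'}$ weakly on $B$.

By Montel's theorem, pass to a subsequence with $d_k(\tau)\to d(\tau)$ and $\nu_k\to\nu$. The measure $dd^cu$ has mass at most $\eps/k$ on each graph $h_x$. Thus $\nu$ is carried by leaves, and it is dominated. The measure $(\ev_\tau)_*\nu$ is supported in $\bar B'$ and has mass at least $\mu_\tau(\bar B')-d(\tau)$. Since $\nu\le\nu_D$,
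$$
\big(\mu_\tau-(\ev_\tau)_*\nu_D\big)(\bar B')\le d(\tau).
$$
Sum over finitely many balls $B'$ covering $M$, using a common $c$. In case (a), rename $c\delta$ as $\delta$.
\end{proof}

\section{Uniqueness: Proof of Theorems \ref{Main} and \ref{Moser}}\label{SecMain}

We first join the discs into leaves that cross the strip.

\begin{lem}\label{Cross}
For almost every $t_0\in(-a,a)$ and every $T'<T$, the defect of $P_\eps=(0,T')\times(t_0-\eps,t_0+\eps)$ tends to $0$ as $\eps\to0$.
\end{lem}

\begin{proof}
Consider first $P=(0,\eta)\times J$, where $J=(t_0-\eta,t_0+\eta)$. With $c$ as in Proposition \ref{Defect}(b), put $s_j=\eta(1+c/10)^{-j}$. Each row $(s_{j+2},s_j)\times J$ is a chain of overlapping rectangles with sides comparable to $s_j$. We choose them with bounded overlap, and so small that each is contained in $D(\tau,cs)$ for every one of its points $\tau$. The defect of each is then at most the average of $\df D(\tau,cs)$ over it.

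Apply Lemma \ref{Glue} along each row, and then to successive rows. All the intersections involved are rectangles. We obtain
$$
\df P\le C\int_P\df D(\tau,cs)\,\frac{ds\,dt}{s^2},
$$
which tends to $0$ with $\eta$.

Next let $P'=(\eta/2,T')\times(t_0-\delta/4,t_0+\delta/4)$. It is a chain of squares of side $\delta/2$, so in the same way
$$
\df P'\le C\delta^{-2}\int_{P'}\df D(\tau,\delta)\,ds\,dt.
$$
By Proposition \ref{Defect}(a), the integral of the right side over a compact interval of values of $t_0$ is $O(\delta\log\frac1\delta)$. As $\df P'$ is monotone in $\delta$, it tends to $0$ for almost every $t_0$. We may arrange this simultaneously for all rational $\eta$ and $T'$. For small $\eps$ we have $P_\eps\subset P\cup P'$, and Lemma \ref{Glue} completes the proof.
\end{proof}

We use the following theorem of Ambrosio \cite[Sections 4--6]{A}. Let $Y$ be a bounded vector field of bounded variation on $M$, with zero divergence for $\omega^n$. Then $Y$ has a measure-preserving flow, unique almost everywhere. Moreover, a finite measure on integral curves of $Y$ whose marginals at all times are at most $C\omega^n$ is carried by orbits of this flow. The theorem is stated in \cite{A} for fields with bounded divergence in Euclidean space. It transfers to $M$ by cutting off in charts, since integral curves have bounded speed. By Lemma \ref{Semi} it applies to $Y_v$.

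\begin{proof}[Proof of Theorems \ref{Main} and \ref{Moser}]
Fix $t_0$ as in Lemma \ref{Cross} and let $\nu=\nu_{P_\eps}$. By Lemma \ref{Bdry}, each leaf $h$ over $P_\eps$ has a locally Lipschitz boundary curve $x(t)=h(it)$. Letting $s\to0$ in the domination inequality gives $(\ev_{it})_*\nu\le\omega^n$. By Fubini's theorem, for $\nu$-almost every leaf the function $v$ is differentiable at $x(t)$ for almost every $t$. Thus $x$ is an integral curve of $Y_v$. Ambrosio's theorem gives, for $\nu$-almost every leaf,
$$
x(t)=\exp\big((t-t_0)Y_v\big)z,\qquad z=x(t_0).
$$

So $f_\tau(z):=h(\tau+it_0)$ is a holomorphic extension of the orbit of $z$. Such an extension is determined by its boundary values, by reflection in a chart and the identity theorem. Hence $f_s(z)$ depends only on $\omega$ and $v$. It is defined, and measurable in $z$, almost everywhere for the measure $\lambda_\eps=(\ev_{it_0})_*\nu\le\omega^n$. Moreover $(f_s)_*\lambda_\eps\le\mu_{s+it_0}$.

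The mass of $\lambda_\eps$ tends to $V$ as $\eps\to0$. Since $T'<T$ is arbitrary, the extensions in Theorem \ref{Moser} exist for almost every $z$, and
\begin{equation}\label{push}
(f_s)_*\omega^n=\mu_{s+it_0},\qquad0\le s<T.
\end{equation}

The function $\partial_\tau\vp$ is holomorphic along $h$ by Lemma \ref{Lift}. Its boundary values are $\frac12v(x(t))$, and these are constant because $dv(Y_v)=0$. Hence, for almost every $z$,
\begin{equation}\label{cons}
(\partial_\tau\vp)(s+it_0,f_s(z))=\tfrac12v(z),\qquad0\le s<T.
\end{equation}

Now let $\tilde\vp$ be another $C^{1,1}$ solution. For almost every $t_0$, both \eqref{push} and \eqref{cons} hold for $\vp$ and for $\tilde\vp$, with the same maps $f_s$. Two bounded $\omega$-psh functions on $M$ with the same Monge--Amp\`ere measure differ by a constant \cite{Bl}. By \eqref{push} and continuity, $\vp-\tilde\vp$ is therefore a real $C^1$ function of $\tau$ alone. By \eqref{cons} its $\tau$-derivative vanishes on a dense set. So it is constant, and it is zero by the initial condition.

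As $a$ was arbitrary, $\vp=\tilde\vp$ on $S_T\times M$. Translates of $\vp$ in $t$ are solutions, so $\vp$ is independent of $t$. Then \eqref{push} and \eqref{cons} become \eqref{Laws}.
\end{proof}

\section{Lifespan of generic Cauchy data: Proof of Theorem \ref{Generic}}\label{SecGeneric}

For $v\in C^2(M)$ the flow of $Y_v$ is the classical one. For $j\ge1$ let $E_j(v)$ be the set of points whose orbit extends to a $j$-Lipschitz map on $[0,j^{-2}]\times[-j^{-2},j^{-2}]$ that is holomorphic in the interior. Put
$$
\mathcal F_j=\Big\{v\in C^r(M):\ \int_{E_j(v)}\omega^n\ge V/2\Big\}.
$$
By Theorem \ref{Moser}, every $v$ admitting a $C^{1,1}$ solution lies in some $\mathcal F_j$. By the Arzel\`a--Ascoli theorem, the condition $z\in E_j(v)$ is closed in $(z,v)$. So $\mathcal F_j$ is closed, by Fatou's lemma. Smooth Morse functions are dense. It therefore suffices to show that no smooth Morse function $v$ is an interior point of $\mathcal F_j$.

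Choose finitely many small disjoint closed balls, avoiding the critical points of $v$, whose union $E$ has measure greater than $V/2$. Choose $\xi\in C^\infty(M)$ with $Y_v\xi>0$ on $E$, by taking a suitable coordinate function on each ball. Then $Y_\xi\ne0$ on $E$. For an integer $l\ge3$ put
$$
v_N=v+N^{-l}\sin(N\xi).
$$
Any given neighbourhood of $v$ in $C^r(M)$ contains $v_N$, if we take first $l$ and then $N$ large. We show that $E_j(v_N)\cap E=\emptyset$ for large $N$, so that $v_N\notin\mathcal F_j$.

Let $x(t)$ and $x_N(t)$ be the orbits of $z\in E$ for $v$ and $v_N$, written in a chart, and put $\theta=\xi\circ x$. All the estimates below are uniform in $z$. For small $|t|$ we have $\theta'\ge c$. Since $Y_{v_N}=Y_v+N^{1-l}\cos(N\xi)Y_\xi$, Gronwall's inequality gives $|x_N-x|\le C|t|N^{1-l}$. Hence
$$
\dot x_N=\dot x+N^{1-l}\big(\cos(N\theta)\,Y_\xi(z)+O(|t|)\big).
$$
Let $\chi(t)\ge0$ be smooth, of integral $1$, and supported in $(-\eps,\eps)$. By nonstationary phase,
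$$
\int\chi\,e^{-iN\theta}\,\dot x_N\,dt=N^{1-l}\big(\tfrac12Y_\xi(z)+O(\eps)\big)+O(N^{-l}).
$$
Fix $\eps<j^{-2}$ so small that this has norm at least $cN^{1-l}$ for large $N$.

Suppose that $z\in E_j(v_N)$, and let $h$ be the extension of $x_N$. Extend $\chi$ and $\theta$ to small $s\ge0$ by their Taylor polynomials of degree $l$ at $t$, evaluated at $t-is$. Multiply $\chi$ by a fixed cutoff in $s$, with support so small that $h$ stays in the chart. The extensions have $\bar\partial$-derivatives $O(s^l)$, and $\operatorname{Im}\theta\le-cs$ on the support of $\chi$. Since $h$ is holomorphic and $j$-Lipschitz, Stokes' theorem applied to $\chi e^{-iN\theta}dh$ bounds the same integral by
$$
C\int_0^\infty Ns^le^{-cNs}\,ds=O(N^{-l}).
$$
For large $N$ this is a contradiction, and Theorem \ref{Generic} follows. \qed

\end{document}
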